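\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.125in]{geometry}
\usepackage{float}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\floatstyle{ruled}
\newfloat{fragment}{H}{lop}
\floatname{fragment}{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\avg}{avg}
\renewcommand{\epsilon}{\varepsilon}

\title{Learning Functions of $n^{\Omega(1)}$ Halfspaces in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A halfspace in $\R^n$ can be PAC learned in polynomial time under any distribution, but little is known once several halfspaces are combined. The first algorithm to run in time $2^{o(n)}$, even for an intersection of two halfspaces, was given recently by Alman, Patel and Servedio. It learns any Boolean function of $k$ halfspaces in time $2^{\sqrt n(\log n)^{O(k)}}$. This bound stops being subexponential when $k$ reaches order $\log n/\log\log n$.

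Is subexponential learning limited to so few halfspaces? We show that it is not. We learn any function of $k$ halfspaces, with no assumption on the distribution, the weights or the margins, in time $2^{O(k^{7/3}n^{5/6}\log n)}$. This is subexponential for up to $n^{1/14-o(1)}$ halfspaces. For $k=n^{o(1)}$ the running time improves to $2^{n^{3/4+o(1)}}$. The algorithm repeatedly uses the dichotomy behind robust subspace recovery: a set of points either has a dense subspace or can be put in radial isotropic position.
\end{abstract}

\section{Introduction}

Linear classifiers are among the few concept classes that we know how to learn with no assumption on the data. Linear programming finds a halfspace consistent with the sample, and that halfspace generalizes~\cite{BEHW}. The natural next step is to combine several halfspaces. Intersections give convex polyhedra, and arbitrary combinations give threshold networks with a bounded number of units in the first layer.

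These classes have been studied for more than three decades, but the fast algorithms all need a well-behaved distribution or a large margin. Without such assumptions, no algorithm with running time $2^{o(n)}$ was known even for two halfspaces until the work of Alman, Patel and Servedio~\cite{APS}. Their algorithm takes time $2^{\sqrt n(\log n)^{O(k)}}$ for $k$ halfspaces. Each additional halfspace multiplies the exponent by a polylogarithmic factor, so the guarantee is lost before $k=\log n$. This leaves a basic question:
\begin{center}
{\slshape Can we learn a combination of $n^{\Omega(1)}$ arbitrary halfspaces in subexponential time?}
\end{center}
We answer it affirmatively, in the following standard model.

\begin{definition}
A \emph{function of $k$ halfspaces} has the form $f(x)=F(h_1(x),\dots,h_k(x))$, where $h_1,\dots,h_k$ are indicators of halfspaces in $\R^n$ and $F\colon\{0,1\}^k\to\{0,1\}$ is arbitrary. A \emph{learner} is given $n,k,\epsilon,\delta$ and independent examples $(x,f(x))$, with $x$ drawn from an unknown and arbitrary distribution. With probability $1-\delta$ it must output a hypothesis that errs with probability at most $\epsilon$.
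\end{definition}

We count arithmetic operations on real numbers and allow the learner to draw Gaussian random variables. The hypothesis need not be a function of $k$ halfspaces.

\subsection{Complexity of Learning Functions of Halfspaces}

Our first result makes the exponent polynomial in $k$ while keeping it sublinear in $n$.

\begin{theorem}\label{thm:one}
For $2\le k\le\sqrt n$, functions of $k$ halfspaces in $\R^n$ can be learned in time
\[
2^{O(k^{7/3}n^{5/6}\log n)}\cdot\poly(1/\epsilon,\log(1/\delta)).
\]
\end{theorem}

For every fixed $c>0$, it follows that $n^{1/14-c}$ halfspaces can be learned in time $2^{n^{1-\Omega(c)}}$. To our knowledge, no $2^{o(n)}$ algorithm was known for $n^{\Omega(1)}$ halfspaces of arbitrary weight, even for intersections and even over $\{0,1\}^n$. Theorem~\ref{thm:one} is the case $L=1$ of a tradeoff between the two parameters.

\begin{theorem}\label{thm:main}
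Let $2\le k\le\sqrt n$, let $L\ge1$ be an integer, and put $\kappa=1/(2^{L+1}-1)$. Functions of $k$ halfspaces in $\R^n$ can be learned in time $2^{O(T)}\cdot\poly(1/\epsilon,\log(1/\delta))$, where
\[
T=O\Big(L^2\,k^{L+(3-\kappa)/2}\,n^{(3+\kappa)/4}\log n\Big).
\]
In particular, $T=n^{3/4+o(1)}$ is achievable whenever $k=n^{o(1)}$.
\end{theorem}

There is good evidence that the exponent must grow polynomially with $k$. Parities of $k$ variables are functions of $k$ halfspaces, and statistical query algorithms need time $\binom nk^{\Omega(1)}$ to learn them~\cite{BFJKMR}. We do not determine the best exponent. For constant $k$ the algorithm of~\cite{APS} remains faster than ours. It remains open whether $2^{\poly(k,\log n)\sqrt n}$ is possible, and whether intersections of $n$ halfspaces can be learned in time $2^{o(n)}$.

\subsection{Radial Isotropic Position and Pure Regions}

The learner is built from a procedure that finds a simple region on which all the hidden halfspaces are nearly constant.

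\begin{theorem}[informal]\label{thm:informal}
Given any finite set of points, a random process that does not see the halfspaces produces, with probability $2^{-O(T)}$, a region that contains a $2^{-O(T)}$ fraction of the points and in which $96\%$ of the points lie in one cell of the $k$ hyperplanes. The region is defined by $O(T)$ quadratic inequalities.
\end{theorem}

The starting point is the duality that Hardt and Moitra~\cite{HM} developed for robust subspace recovery. Either a $d$-dimensional subspace contains more than a $d/n$ fraction of the points, or a linear map puts the points in approximate radial isotropic position. In that position every hyperplane has margin about $1/\sqrt n$ on a noticeable fraction of the points. We can exploit this margin with a \emph{filter}, which keeps the points that are well correlated with a random Gaussian vector. With probability $2^{-\tilde O(\sqrt n)}$ the filter favors one side of the hyperplane so strongly that the halfspace becomes nearly constant.

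The difficulty is that the filter for one halfspace may favor exactly the rare points on the wrong side of an earlier one. Making each filter much stronger than all later ones prevents this, but the cost is exponential in $k$. We use two other ideas.

First, we give all these filters the same strength, and we \emph{undo} a filter once its halfspace has been spoiled. Undoing is done by a second filter in the opposite direction. We then recompute radial isotropic position and treat the halfspace again. A soft minimum of the sum of the $k$ margins rises by about $1/\sqrt n$ in each such round. So after about $kY\sqrt n$ rounds, either all halfspaces are nearly constant, or one of them has the much larger margin $Y$ on many points.

Second, a halfspace with a large margin can be fixed by a different kind of filter, which we call a \emph{cut}. A cut suppresses the wrong side by a factor $e^{-P}$ and succeeds with probability about $e^{-O(P/Y^2)}$. It keeps a noticeable fraction of the points, so it does little harm to earlier cuts. Because spoiled filters are undone, $P=\tilde O(k^2\sqrt n)$ is enough to outlast everything that follows. The total exponent is about $k^2Yn+k^3\sqrt n/Y^2$, and balancing the two terms gives Theorem~\ref{thm:one}. Applying the second idea recursively gives Theorem~\ref{thm:main}.

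\subsection{Related Work}

The closest work is~\cite{APS}. We take from it the plan of finding a region on which the halfspaces are nearly constant by alternating radial isotropic transformations with Gaussian filters. What we add is the undoing of filters, the potential function that analyzes it, and the hierarchy of cuts. Amplifying a small bias into a nearly monochromatic set also appears in Lovett's bound for the log-rank problem~\cite{Lovett}. The cost $1/Y^2$ of a cut is familiar from learning by random projection~\cite{AV}.

Radial isotropic position goes back to Barthe~\cite{Barthe} and Forster~\cite{Forster}. Hardt and Moitra~\cite{HM} gave a polynomial time algorithm for it, and we use the strongly polynomial version of Diakonikolas, Tzamos and Kane~\cite{DTK}. It has been applied to a single halfspace in active learning~\cite{HKLM} and in learning with noise~\cite{DKT}. Like the latter work, we classify the data one region at a time.

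Intersections of halfspaces can be learned much faster under uniform or log-concave distributions~\cite{BK,KOS,Vempala}, or when there is a margin~\cite{AV,KS}. Polynomial threshold representations do not give subexponential algorithms in general, since an intersection of two halfspaces can require degree $\Omega(n)$~\cite{Sherstov}. Lattice assumptions rule out polynomial time for intersections of $n^{\Omega(1)}$ halfspaces~\cite{KSh}, and for far fewer~\cite{Tiegel}.

\section{Frames and Margins}\label{sec:frames}

In Sections~\ref{sec:frames}--\ref{sec:region} we work with finite multisets of nonzero points in $\R^n$. There are hidden vectors $w_1,\dots,w_k$, and $\ip{w_i}{x}\ne0$ for every $i$ and every point $x$. We write $\avg_X$ for the average over a multiset $X$. For $J\subseteq[k]$, we say that $X$ is \emph{$\beta$-pure for $J$} if all but a $\beta$ fraction of its points have the same sign vector $(\mathrm{sign}\ip{w_i}{x})_{i\in J}$.

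\begin{definition}
A \emph{frame} is a subspace $V$ of some dimension $d\ge1$ together with an invertible linear map $A\colon V\to\R^d$. For nonzero $x\in V$ we write $u(x)=Ax/\|Ax\|$.
\end{definition}

We use the following algorithmic form of the dichotomy between dense subspaces and radial isotropic position.

\begin{theorem}[\cite{DTK}]\label{thm:frame}
There is a randomized algorithm that, given a nonempty multiset $X\subset\R^n\setminus\{0\}$, runs in time $\poly(n,|X|)$ and with probability at least $1/2$ returns a frame $(V,A)$ with the following properties. If $d=\dim V$, then $|X\cap V|\ge\frac dn|X|$, and for every unit vector $v\in\R^d$,
\[
\avg_{x\in X\cap V}\ip{v}{u(x)}^2\ge\frac1{2d}.
\]
\end{theorem}

Fix a frame whose subspace contains one of our points, and fix $i\in[k]$. There is a unique $v\in\R^d$ with $\ip{v}{Ax}=\ip{w_i}{x}$ on $V$, and $v\neq0$. We call the two functions
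\[
y(x)=\pm\ip{v/\|v\|}{u(x)}
\]
the \emph{margin functions} of halfspace $i$ in this frame. They take values in $[-1,1]$, and the sign of either one determines the sign of $\ip{w_i}{x}$. Throughout, let $\gamma=1/(2\sqrt n)$.

\begin{claim}\label{claim:margin}
In a frame with the properties of Theorem~\ref{thm:frame}, every halfspace has a margin function $y$ such that $y\ge\gamma$ on at least a $1/(8n)$ fraction of $X\cap V$.
\end{claim}

\begin{proof}
We have $\avg y^2\ge1/(2n)$, $\gamma^2=1/(4n)$ and $|y|\le1$. Hence $|y|\ge\gamma$ on at least a $1/(4n)$ fraction of the points. Choose the more common sign among these points.
\end{proof}

\section{Gaussian Filters}\label{sec:filters}

Our algorithm maintains a current multiset $X$ and shrinks it by two kinds of \emph{moves}.
\begin{itemize}
\item A \emph{frame move} runs Theorem~\ref{thm:frame} on $X$, records the frame $(V,A)$, and replaces $X$ by $X\cap V$.
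\item A \emph{filter} takes a recorded frame and a threshold $\tau>0$. It draws a fresh $z\sim N(0,I_d)$ and replaces $X$ by $\{x\in X\colon\ip{z}{u(x)}\ge\tau\}$.
\end{itemize}
The current multiset lies in the subspace of every recorded frame, so all their margin functions remain defined.

We say that a move achieves a property \emph{at cost $c$} if, with probability at least $e^{-c}$, its outcome has the property and retains at least an $e^{-c}$ fraction of the current points. For example, a frame move achieves the guarantees of Theorem~\ref{thm:frame} at cost $\ln(2n)$.

The next lemma says that a filter can imitate a reweighting of the points by a function of their hidden margins. Let $Q(t)$ be the probability that a standard Gaussian exceeds $t$.

\begin{lemma}\label{lem:filter}
Let $y$ be a margin function in a recorded frame, let $\rho\ge0$, and put $p(s)=Q(\tau-\rho s)$. Let $\varphi\colon X\to[0,\infty)$, and let $a,b>0$ satisfy
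\[
\avg_X p(y)\ge a,\qquad \avg_X \varphi\,p(y)\le b.
\]
Then with probability at least $(a/4)^2e^{-\rho^2}$, the filter with this frame and threshold $\tau$ returns $X'$ with
\[
|X'|\ge\frac a4|X|\qquad\text{and}\qquad\avg_{X'}\varphi\le\frac{2b}a.
\]
\end{lemma}

\begin{proof}
Write $y(x)=\ip{v}{u(x)}$ with $\|v\|=1$. Suppose first that $z$ is drawn from $N(\rho v,I)$. Then $x$ survives with probability $p(y(x))$. The random variable
\[
W=\frac{|X'|}{|X|}-\frac a{2b}\cdot\frac1{|X|}\sum_{x\in X'}\varphi(x)
\]
has expectation at least $a/2$ and never exceeds $1$. So the event $W\ge a/4$ has probability at least $a/4$. This event implies both conclusions.

The density of $N(\rho v,I)$ with respect to $N(0,I)$ is $\exp(\rho\ip zv-\rho^2/2)$, and its second moment under $N(0,I)$ is $e^{\rho^2}$. By Cauchy--Schwarz, the same event has probability at least $(a/4)^2e^{-\rho^2}$ under $N(0,I)$.
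\end{proof}

We apply the lemma in two regimes. The first imitates the weight $e^{\lambda y}$.

\begin{corollary}[Tilt]\label{cor:tilt}
For every $\alpha\ge1$ there is $\lambda\in[\alpha^2,2\alpha^2]$ with the following property. Suppose $y\ge\theta$ on at least a $\pi$ fraction of $X$, where $\theta\in[0,1]$ and $\pi>0$. Let $G\colon X\to(0,\infty)$. Then the filter with threshold $\alpha$ achieves
\[
\avg_{X'}G\,e^{-\lambda y}\le\frac2\pi\,e^{-\lambda\theta/2}\avg_XG
\]
at cost $O(\alpha^2+\ln(1/\pi))$.
\end{corollary}

\begin{proof}
Let $h=-Q'/Q$. We use the standard bounds $t\le h(t)\le t+1/t$ for $t>0$, and $0\le h'(t)\le1$ for all real $t$. The latter hold because $h(t)$ and $1-h'(t)$ are the mean and variance of a standard Gaussian conditioned to exceed $t$, and $h'(t)=h(t)(h(t)-t)$.

Take $\rho=\tau=\alpha$ and put $\lambda=\alpha h(\alpha)\in[\alpha^2,\alpha^2+1]$. The function $\ln p(s)=\ln Q(\alpha-\alpha s)$ has derivative $\lambda$ at zero, and its second derivative lies in $[-\alpha^2,0]$. Hence
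\[
p(s)\le p(0)e^{\lambda s}\quad\text{for all }s,\qquad
p(\theta)\ge p(0)e^{\lambda\theta-\alpha^2\theta^2/2}\ge p(0)e^{\lambda\theta/2}.
\]
Since $p$ is increasing, Lemma~\ref{lem:filter} applies with $\varphi=Ge^{-\lambda y}$, $a=\pi p(0)e^{\lambda\theta/2}$ and $b=p(0)\avg_XG$. The cost bound follows from $p(0)=Q(\alpha)\ge e^{-O(\alpha^2)}$.
\end{proof}

Note that $\theta=0$ is allowed. A tilt therefore loses only a factor $2/\pi$ whenever $y\ge0$ on a $\pi$ fraction of the points, and this is how we will undo earlier tilts. The second regime requires a large margin.

\begin{corollary}[Cut]\label{cor:cut}
Let $Y,P,\pi>0$, and suppose $y\ge Y$ on at least a $\pi$ fraction of $X$. Let $G\colon X\to[0,\infty)$ have $\avg_XG\le1$. Then the filter with threshold $\sqrt{2P}$ achieves
\[
\avg_{X'}\big(G+e^P\,\mathbf 1[y\le0]\big)\le\frac8\pi
\]
at cost $O(1+P/Y^2+\ln(1/\pi))$.
\end{corollary}

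\begin{proof}
Take $\tau=\sqrt{2P}$ and $\rho=\tau/Y$. Then $p(s)\ge1/2$ for $s\ge Y$, and $p(s)\le Q(\sqrt{2P})\le e^{-P}$ for $s\le0$. Apply Lemma~\ref{lem:filter} with $\varphi=G+e^P\mathbf 1[y\le0]$, $a=\pi/2$ and $b=2$.
\end{proof}

\section{Finding a Pure Region}\label{sec:region}

Here we prove Theorem~\ref{thm:informal}. Fix $2\le k\le\sqrt n$ and $L\ge1$. We first set the parameters, all of which depend only on $n$, $k$ and $L$.

\paragraph{Margins.} Put
\[
K=(\sqrt n/k)^{1/(2-2^{-L})},\qquad Y_\ell=\frac{(2K)^{2^{\ell-1-L}}}{K}\quad(1\le\ell\le L+1).
\]
Then $1\le K\le n^{1/3}$, and
\begin{equation}\label{eq:Y}
\gamma<Y_1<\dots<Y_{L+1}=2,\qquad Y_{\ell+1}=KY_\ell^2,\qquad Y_1\sqrt n\le2kK.
\end{equation}

\paragraph{Counts.} Put $S=\lceil8kY_1/\gamma\rceil$ and $N=k^LS$. By~\eqref{eq:Y} we have $S\le33k\sqrt n$ and $S=O(k^2K)$. Put $M_1=k+1$ and $M_{\ell+1}=k(M_\ell+1)$. Since $M_{\ell+1}+2\le k(M_\ell+2)$, we have $M_\ell\le3k^\ell$.

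\paragraph{Strengths.} Put $\eta=1/(100L)$, $B=10^5Ln^2k^{L+1}$ and $\alpha^2=(4/\gamma)\ln B$. Let $\lambda$ be given by Corollary~\ref{cor:tilt} for this $\alpha$. Then
\begin{equation}\label{eq:B}
e^{\lambda\gamma/4}\ge B\ge\max\{32n^2k/\eta,\ 16N/\eta\}.
\end{equation}
For $1\le\ell\le L$, put $P_\ell=4\alpha^2M_{\ell+1}Y_{\ell+1}$, so that $P_\ell\ge2\lambda M_{\ell+1}Y_{\ell+1}$.

\paragraph{Budget.} Put $T=C_0Lk^{L+2}K\alpha^2$ for a sufficiently large absolute constant $C_0$. We have $\alpha^2=O(L\sqrt n\log n)$ and $K=(\sqrt n/k)^{(1+\kappa)/2}$. So $T$ satisfies the bound stated in Theorem~\ref{thm:main}.

\begin{fragment}
\caption{{\sc FindRegion}}
\textbf{Input:} a nonempty labeled multiset $X_0$
\begin{enumerate}\itemsep0pt
\item Set $X=X_0$. Repeat the following at most $5N$ times, failing if $X$ becomes empty.
\item \quad Make one move, chosen uniformly from the frame move and all filters that use a recorded frame and a threshold in $\{\alpha,\sqrt{2P_1},\dots,\sqrt{2P_L}\}$.
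\item \quad If $|X|\ge e^{-T}|X_0|$ and at least $96\%$ of $X$ has one label, return that label and the region defined by the moves made so far.
\item Fail.
\end{enumerate}
\end{fragment}

\begin{theorem}\label{thm:region}
If the label of every point of $X_0$ is determined by the signs of $\ip{w_1}{x},\dots,\ip{w_k}{x}$, then {\sc FindRegion} returns a region with probability at least $e^{-T}$.
\end{theorem}

To prove this we describe a good sequence of moves. A \emph{strategy} knows $w_1,\dots,w_k$. Given the outcomes so far, it either stops or names the next move and a property for that move to achieve. We follow it only along runs in which every move achieves its property and retains the promised fraction of points. The \emph{cost} of a strategy is the largest total cost of the moves on such a run.

Our strategies compute each frame for one particular halfspace. We call the margin functions of that halfspace in that frame \emph{new}. The \emph{height} of a point that survives a run is
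\[
H(x)=\max\big(\{\gamma\}\cup\{|y(x)|\colon y\text{ is a new margin function of this run}\}\big).
\]
Always $\gamma\le H\le1$.

The following lemma is the heart of the proof. Part (a) says that a strategy can inflate a prescribed rare set only at points of large height. Part (b) says that it makes progress.

\begin{lemma}\label{lem:level}
Let $1\le\ell\le L+1$, let $X$ be nonempty, let $J\subseteq[k]$, and let $g\colon X\to[0,\infty)$ have $\avg_Xg\le1$. There is a strategy of cost $O(\ell\,k^{\ell+1}K\alpha^2)$ that makes at most $5k^{\ell-1}S$ moves and computes at most $k^{\ell-1}S$ frames, all for halfspaces in $J$. It ends with a multiset $X'$ such that:
\begin{enumerate}
\item[(a)] $\avg_{X'}g\,e^{-\lambda M_\ell H}\le1$;
\item[(b)] either $H\ge Y_\ell$ on at least an $\eta$ fraction of $X'$, or $X'$ is $2\ell\eta$-pure for $J$.
\end{enumerate}
\end{lemma}

We call this the \emph{level-$\ell$ strategy} and construct it by induction on $\ell$.

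\subsection{The First Level: Tilting and Undoing}

For each $i\in J$ the strategy keeps a function $y_i$. It is either identically zero or a margin function of halfspace $i$, and initially it is zero. Define
\[
G=\frac{1+g}2\,\exp\Big(-\lambda\sum_{i\in J}y_i\Big).
\]
The potential is the average of $G$ over the current multiset. Initially it is at most $1$.

The strategy runs for at most $S$ rounds. In each round it looks for an $i\in J$ such that $y_i\le0$ on at least an $\eta/k$ fraction of the current points. If there is none, it stops. Otherwise it does the following.
\begin{enumerate}
\item \emph{Undo.} If $y_i$ is not identically zero, apply Corollary~\ref{cor:tilt} to the margin function $-y_i$ and the current $G$, with $\theta=0$ and $\pi=\eta/k$. Then set $y_i$ to zero.
\item \emph{Renew.} Make a frame move. Let $y$ be the margin function of halfspace $i$ given by Claim~\ref{claim:margin}.
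\item \emph{Tilt.} Apply Corollary~\ref{cor:tilt} to $y$ and the current $G$, with $\theta=\gamma$ and $\pi=1/(8n)$. Then set $y_i=y$.
\end{enumerate}

\begin{claim}\label{claim:round}
Each round multiplies the potential by at most $e^{-\lambda\gamma/4}$.
\end{claim}

\begin{proof}
Step~1 replaces $G$ by $Ge^{\lambda y_i}=Ge^{-\lambda(-y_i)}$. By Corollary~\ref{cor:tilt}, the potential grows by a factor of at most $2k/\eta$. Step~2 leaves $G$ unchanged and keeps at least a $1/n$ fraction of the points, so the potential grows by a factor of at most $n$. Step~3 replaces $G$ by $Ge^{-\lambda y}$ and multiplies the potential by at most $16n\,e^{-\lambda\gamma/2}$. The product of these factors is $(32n^2k/\eta)e^{-\lambda\gamma/2}$, and the claim follows from~\eqref{eq:B}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:level} for $\ell=1$]
There are at most $3S$ moves, each of cost $O(\alpha^2)$, and at most $S$ frames. The total cost is $O(k^2K\alpha^2)$.

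Suppose the strategy completes $s$ rounds. Since $\sum_iy_i\le kH$, Claim~\ref{claim:round} gives
\begin{equation}\label{eq:potential}
\avg_{X'}(1+g)\,e^{-\lambda kH}\le2e^{-s\lambda\gamma/4}.
\end{equation}
Part (a) follows, because $M_1=k+1$ and $e^{-\lambda H}\le e^{-\lambda\gamma}\le1/2$.

If $s<S$, then each $y_i$ is positive on all but an $\eta/k$ fraction of $X'$. Hence $X'$ is $\eta$-pure for $J$. If $s=S$, the right side of~\eqref{eq:potential} is at most $2e^{-2\lambda kY_1}$. By Markov's inequality, the fraction of points with $H<Y_1$ is then at most $2e^{-\lambda kY_1}\le1/2$. This proves (b).
\end{proof}

\subsection{Higher Levels: Cutting}

Let $1\le\ell\le L$, and suppose the level-$\ell$ strategy is available. Put $\pi=\eta/(2N)$. The level-$(\ell+1)$ strategy keeps a set $J'$ of halfspaces that have not been cut, and a function $G\ge0$ whose average over the current multiset is at most $1$. Initially $J'=J$ and $G=g$. While $J'$ is nonempty, it performs the following round.
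\begin{enumerate}
\item Run the level-$\ell$ strategy on the current multiset with $J'$ and $G$. Let $\widetilde H$ be the height for this inner run, and replace $G$ by $Ge^{-\lambda M_\ell\widetilde H}$.
\item If the current multiset is $2\ell\eta$-pure for $J'$, stop.
\item Otherwise $\widetilde H\ge Y_\ell$ on at least an $\eta$ fraction of the points. The inner run has at most $2N$ new margin functions, counting both signs, and $Y_\ell>\gamma$. So one of them, say $y$, satisfies $y\ge Y_\ell$ on at least a $\pi$ fraction of the points. It belongs to some $i\in J'$.
\item Apply Corollary~\ref{cor:cut} to $y$ and $G$, with $Y=Y_\ell$ and $P=P_\ell$. Replace $G$ by $\frac\pi8\big(G+e^{P_\ell}\mathbf 1[y\le0]\big)$, and remove $i$ from $J'$.
\end{enumerate}
The average of $G$ remains at most $1$, by part (a) in step~1 and by Corollary~\ref{cor:cut} in step~4. There are at most $k$ rounds.

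\begin{proof}[Proof of Lemma~\ref{lem:level} for $\ell+1$]
Let $H$ be the height for the whole run. It is at least the height for each inner run. Let $E$ be the set of points of $X'$ at which $y\le0$ for some margin function $y$ used in step~4 of this strategy.

By~\eqref{eq:B}, we have $\pi/8\ge e^{-\lambda\gamma}\ge e^{-\lambda H}$. So at each point of $X'$, a round multiplies each term of $G$ by a factor of at least $e^{-\lambda(M_\ell+1)H}$. Since $M_{\ell+1}=k(M_\ell+1)$, the final function satisfies
\begin{equation}\label{eq:G}
G\ge\big(g+e^{P_\ell}\mathbf 1_E\big)\,e^{-\lambda M_{\ell+1}H}.
\end{equation}
As $\avg_{X'}G\le1$, this proves (a).

For (b), suppose that less than an $\eta$ fraction of $X'$ has $H\ge Y_{\ell+1}$. At a point of $E$ with $H<Y_{\ell+1}$, inequality~\eqref{eq:G} and the choice of $P_\ell$ give
\[
G\ge e^{P_\ell-\lambda M_{\ell+1}Y_{\ell+1}}\ge e^{\lambda M_{\ell+1}Y_{\ell+1}}\ge e^{\lambda\gamma}\ge1/\eta.
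\]
Such points form at most an $\eta$ fraction of $X'$. Hence $E$ is at most a $2\eta$ fraction of $X'$. Outside $E$, every halfspace in $J\setminus J'$ is constant. Either $J'$ is empty, or the strategy stopped in step~2 and $X'$ is $2\ell\eta$-pure for $J'$. In both cases $X'$ is $2(\ell+1)\eta$-pure for $J$.

It remains to bound the resources. By~\eqref{eq:Y},
\[
P_\ell/Y_\ell^2=4\alpha^2M_{\ell+1}K\le12\,k^{\ell+1}K\alpha^2,
\]
and $\ln(1/\pi)\le\ln B\le\alpha^2$. Thus the cost $c_\ell$ of level $\ell$ satisfies
\[
c_{\ell+1}\le kc_\ell+O(k^{\ell+2}K\alpha^2)
\]
with an absolute implied constant. This gives $c_\ell=O(\ell k^{\ell+1}K\alpha^2)$ for all $\ell$. The bound on the number of frames grows by a factor $k$ per level. The number of moves $m_\ell$ satisfies $m_1\le3S$ and $m_{\ell+1}+2\le k(m_\ell+1)+2\le k(m_\ell+2)$, so $m_\ell\le5k^{\ell-1}S$.
\end{proof}

\subsection{Following the Strategy at Random}

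\begin{proof}[Proof of Theorem~\ref{thm:region}]
Apply Lemma~\ref{lem:level} to $X_0$ with $\ell=L+1$, $J=[k]$ and $g=0$. For large enough $C_0$ the strategy has cost at most $T/2$. Since $H\le1<Y_{L+1}$, the first alternative in (b) is impossible. So the final multiset is $2(L+1)\eta$-pure for $[k]$, and $2(L+1)\eta\le0.04$. It also contains at least an $e^{-T/2}$ fraction of $X_0$. It therefore passes the test in {\sc FindRegion}.

The strategy makes at most $5N$ moves, all of which are available to the algorithm. At each step the algorithm chooses among at most $1+5N(L+1)\le B$ moves. So whatever the history, it picks the move named by the strategy with probability at least $1/B$. If that move has cost $c$, it then has the required outcome with probability at least $e^{-c}$.

By backward induction on the number of remaining moves, the algorithm follows the strategy to its end, or returns a region earlier, with probability at least $B^{-5N}e^{-T/2}$. Finally,
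\[
5N\ln B\le5N\alpha^2=O(k^{L+2}K\alpha^2),
\]
which is at most $T/2$ for large enough $C_0$.
\end{proof}

\section{The Learning Algorithm}\label{sec:learn}

We now turn pure regions into a decision list~\cite{Rivest}. First append a coordinate $1$ to every example. This makes the points nonzero and the halfspaces homogeneous. On a finite sample we may also shift each threshold slightly, without changing any label, so that no point lies on a hyperplane. The assumptions of Section~\ref{sec:frames} then hold in dimension $n+1$, which we again call $n$.

\begin{fragment}
\caption{{\sc LearnList}}
\textbf{Input:} a labeled sample $X$ of size $m$
\begin{enumerate}\itemsep0pt
\item Set $r=\lceil3e^T\rceil$ and start with an empty list.
\item While $|X|>m/20$:
\item \quad Run {\sc FindRegion} on $X$ until it returns a region and a label. Fail if this takes more than $\lceil e^T\ln(100r)\rceil$ attempts.
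\item \quad Append the region and its label to the list, and remove the points of the region from $X$.
\item Return the hypothesis that labels a point by the first region containing it, and by $0$ if there is none.
\end{enumerate}
\end{fragment}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:one}]
Each iteration removes at least an $e^{-T}$ fraction of the remaining points. Since $e^{-3}<1/20$, there are at most $r$ iterations. By Theorem~\ref{thm:region}, each fails with probability at most $1/(100r)$. If none fails, the hypothesis errs on at most $4\%$ of the removed points and on at most $m/20$ other points. Its empirical error is at most $0.09$.

Next we check that the hypothesis generalizes. Extend each map $A$ linearly to $\R^n$. A frame move restricts to a subspace, which is defined by one quadratic inequality. A filter restricts to the set where
\[
\ip z{Ax}\ge0\qquad\text{and}\qquad\ip z{Ax}^2\ge\tau^2\|Ax\|^2.
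\]
So a region is defined by at most $10N$ inequalities of degree at most two. The sets defined by one such inequality have VC dimension $O(n^2)$. By Sauer's lemma, lists of at most $r$ regions induce at most $(2m)^{O(n^2Nr)}$ labelings of any $2m$ points. The uniform convergence theorem~\cite{VC} then shows that $m=\poly(n,N,r)=2^{O(T)}$ examples suffice for every such list to have true error within $0.1$ of its empirical error, with probability at least $0.99$.

Thus under every distribution, {\sc LearnList} returns a hypothesis of error less than $1/4$ with probability at least $0.98$. Each move takes time $\poly(n,m)$, so the algorithm and its hypothesis both run in time $2^{O(T)}$. Boosting~\cite{Schapire} converts it into a learner with error $\epsilon$ and confidence $1-\delta$ that runs in time $2^{O(T)}\poly(1/\epsilon,\log(1/\delta))$.

If $k=n^{o(1)}$, take $L=\lceil\sqrt{\log n/\log k}\,\rceil$. Then $\kappa\to0$ and $L^2k^{L+2}=n^{o(1)}$, so $T=n^{3/4+o(1)}$. This proves Theorem~\ref{thm:main}. Taking $L=1$ gives $\kappa=1/3$ and $T=O(k^{7/3}n^{5/6}\log n)$, which proves Theorem~\ref{thm:one}.
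\end{proof}

\end{document}
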